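\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ap}{\overline{\mathfrak a_+}}
\newcommand{\aps}{\overline{\mathfrak a_+^\ast}}
\newcommand{\bk}{\backslash}
\newcommand{\spec}{\widetilde\sigma_\Gamma}
\newcommand{\g}{\mathsf g}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Area}{Area}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Exact polyhedral bounds and non-tempered Anosov subgroups]
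{Exact polyhedral bounds on the joint spectrum and non-tempered Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Semisimple Lie groups, joint spectrum, temperedness, Anosov subgroups}
\subjclass[2020]{22E46, 22E40, 58C40}

\begin{abstract}
For an arbitrary discrete subgroup $\Gamma$ of a connected semisimple Lie group $G$, we determine the convex hull of the real part of the joint spectrum of $\Gamma\bk G/K$, and the best bound for the spherical matrix coefficients of $L^2(\Gamma\bk G)$, from at most $\operatorname{rank}(G/K)$ values of Quint's growth indicator function. This gives an exact formula for every polyhedral norm of the spectrum. Lutsko, Weich, and Wolf obtained a formula for the Hermitian norms, and we show that already in $\SL_3(\R)$ theirs fails for all the others. To this end we construct Zariski dense Borel Anosov subgroups of $\SL_3(\R)$ for which $L^2(\Gamma\bk G)$ is not tempered. This disproves a conjecture of Kim, Minsky, and Oh.
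\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected non-compact real semisimple Lie group with finite center, $K$ a maximal compact subgroup, and $\Gamma<G$ a discrete subgroup. The locally symmetric space $\Gamma\bk G/K$ carries three kinds of data:
\begin{enumerate}
\item the spectrum of the invariant differential operators;
\item the exponential growth of the orbits of $\Gamma$;
\item the decay of the matrix coefficients of $L^2(\Gamma\bk G)$.
\end{enumerate}
In rank one, the theorem of Elstrodt and Patterson and its extensions \cite{Els,Pat,Sul,Cor} show that a single number governs all three. Lutsko, Weich, and Wolf \cite{LWW} proved a higher rank version, which is an equality under a symmetry assumption and an inequality in general. The purpose of this article is to prove an equality without that assumption, and to show that their inequality can be strict.

We first fix some notation; details are in Section~\ref{sec:prelim}. Let $\ap\subseteq\fa$ be a closed Weyl chamber, $W$ the Weyl group, $\Pi$ the set of simple restricted roots, $\rho$ the half sum of positive roots, and $\iota$ the opposition involution. We call $\mu\in\aps$ \emph{Hermitian} if $\iota\mu=\mu$. Let $\spec\subseteq\fa_\C^\ast$ be the joint spectrum, $\psi_\Gamma$ Quint's growth indicator function, and $R$ the representation of $G$ on $L^2(\Gamma\bk G)$. For $\mu\in\aps$ and $\lambda\in\fa^\ast$, the \emph{polyhedral norm} and the \emph{modified critical exponent} are
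\begin{align*}
\|\lambda\|_{\mathrm{poly},\mu}&=\inf\{t\ge0\mid \lambda\in t\conv(W\mu)\},\\
\delta'_\Gamma(\mu)&=\inf\{t\in\R\mid \psi_\Gamma\le\rho+t\mu\text{ on }\ap\}.
\end{align*}
The \emph{decay rate} $\theta_\Gamma(\mu)$ is the infimum of the $t\geq0$ such that, for each $\varepsilon>0$,
\[
|\langle R(\exp H)f_1,f_2\rangle|\le C_\varepsilon\, e^{(t\mu-\rho)(H)+\varepsilon\|H\|}\|f_1\|_2\|f_2\|_2
\]
for all $H\in\ap$ and $f_1,f_2\in L^2(\Gamma\bk G)^K$. The main theorem of \cite{LWW} states that
\begin{equation}\label{eq:LWW}
\sup_{\lambda\in\spec}\|\Re\lambda\|_{\mathrm{poly},\mu}=\theta_\Gamma(\mu)\ge\max(0,\delta'_\Gamma(\mu)),
\end{equation}
with equality if $\mu$ is Hermitian.

Our formula uses $\psi_\Gamma$ on finitely many rays only. Let $(v_\alpha)_{\alpha\in\Pi}$ be the basis of $\fa$ dual to $\Pi$, and put
\[
b_\Gamma(\alpha)=\tfrac12\max\bigl(0,\ (\psi_\Gamma-\rho)(v_\alpha+\iota v_\alpha)\bigr).
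\]
We write $\lambda\le\mu$ if this inequality holds on $\ap$, and $\phi_\lambda$ for the elementary spherical function with parameter $\lambda$.

\begin{theorem}\label{thm:main}
Let $G$ be a connected non-compact real semisimple Lie group with finite center and $\Gamma<G$ any discrete subgroup. Among the $\mu\in\aps$ with $\mu(v_\alpha)\ge b_\Gamma(\alpha)$ for all $\alpha\in\Pi$ there is a smallest one, $\mu_\Gamma$. It is Hermitian and has the following properties.
\begin{enumerate}
\item $\mu_\Gamma\in\spec$ and $\Re\spec\subseteq\conv(W\mu_\Gamma)$.
\item For every $g\in G$, the supremum of $|\langle R(g)f_1,f_2\rangle|$ over unit vectors $f_1,f_2\in L^2(\Gamma\bk G)^K$ equals $\phi_{\mu_\Gamma}(g)$.
\item $\psi_\Gamma\le\rho+\mu_\Gamma$, with equality on the cone
\[
F_\Gamma=\{v\in\ap\mid \iota v=v,\ \alpha(v)=0\text{ for all }\alpha\in\Pi\text{ with }\langle\alpha,\mu_\Gamma\rangle=0\}.
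\]
\end{enumerate}
For all $\mu\in\aps$, Hermitian or not,
\begin{equation}\label{eq:main}
\max_{\lambda\in\spec}\|\Re\lambda\|_{\mathrm{poly},\mu}=\theta_\Gamma(\mu)=\max_{\alpha\in\Pi}\frac{b_\Gamma(\alpha)}{\mu(v_\alpha)}.
\end{equation}
\end{theorem}

Here $0/0=0$ and $b/0=\infty$ for $b>0$; if $G$ is simple and $\mu\neq0$, no denominator vanishes. By (i), one real point of the spectrum realizes all the polyhedral norms at once. Taking $\mu_\Gamma=0$ gives a criterion for temperedness.

\begin{corollary}\label{cor:tempered}
$L^2(\Gamma\bk G)$ is tempered if and only if $\psi_\Gamma(v_\alpha+\iota v_\alpha)\le\rho(v_\alpha+\iota v_\alpha)$ for every $\alpha\in\Pi$.
\end{corollary}

Formula \eqref{eq:main} also bounds the defect in \eqref{eq:LWW}.

\begin{corollary}\label{cor:comparison}
If $\mu\in\aps$ is positive on $\ap\setminus\{0\}$, then
\[
\theta_\Gamma(\mu)\le c(\mu)\max(0,\delta'_\Gamma(\mu)),\qquad
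c(\mu)=\max_{\alpha\in\Pi}\frac{\mu(v_\alpha+\iota v_\alpha)}{2\mu(v_\alpha)}.
\]
\end{corollary}

We have $c(\mu)=1$ exactly when $\mu$ is Hermitian, so the equality case of \eqref{eq:LWW} is recovered. One may ask whether the factor $c(\mu)$ is really needed. The smallest root system with $\iota\ne1$ is $A_2$, and there the question is tied to a conjecture of Kim, Minsky, and Oh \cite[Conj.~1.14]{KMO}. It asserts that $\psi_\Gamma\le\rho$, or equivalently that $L^2(\Gamma\bk G)$ is tempered, for every Borel Anosov subgroup of a group of rank at least two. It was proved in \cite[Thm.~1.4]{LWW} except for the four Lie algebras with root system $A_2$, namely $\mathfrak{sl}_3(\R)$, $\mathfrak{sl}_3(\C)$, $\mathfrak{sl}_3(\mathbb H)$ and $\mathfrak e_{6(-26)}$. Equality in \eqref{eq:LWW} for a non-Hermitian $\mu$ would imply it in these cases too. We show that it is false for three of them.

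\begin{theorem}\label{thm:anosov}\
\begin{enumerate}
\item There are Zariski dense Borel Anosov subgroups $\Gamma<G=\SL_3(\R)$ such that $L^2(\Gamma\bk G)$ is not tempered. One can take $\Gamma$ to be free, or isomorphic to the fundamental group of any closed orientable surface of genus at least two. Its limit cone can be taken arbitrarily close to the ray through $\diag(1,0,-1)$.
\item Uniform lattices of $\mathrm{Sp}(2,1)<\SL_3(\mathbb H)$ and of $F_{4(-20)}<E_{6(-26)}$ are Borel Anosov in the larger group, with $\mu_\Gamma=\frac14\rho$ and $\mu_\Gamma=\frac38\rho$, respectively.
\end{enumerate}
\end{theorem}

Part (i) is the substantial statement, and Theorem~\ref{thm:surface} gives a quantitative version. Part (ii) is a short computation, and its examples are not Zariski dense.

\begin{corollary}\label{cor:optimal}
Let $G$ be $\SL_3(\R)$, $\SL_3(\mathbb H)$ or $E_{6(-26)}$, and let $\mu\in\aps$ be non-Hermitian. Then $0<\delta'_\Gamma(\mu)<\theta_\Gamma(\mu)$ for every non-tempered Borel Anosov subgroup $\Gamma<G$, and the constant $c(\mu)$ in Corollary~\ref{cor:comparison} cannot be lowered.
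\end{corollary}

We do not settle the conjecture for $\SL_3(\C)$, which is now its only open case. We also do not know whether $\SL_3(\mathbb H)$ and $E_{6(-26)}$ contain Zariski dense counterexamples.

\subsection{Related results}
The equivalence of temperedness with $\psi_\Gamma\le\rho$ is due to Edwards and Oh \cite{EO} for Zariski dense Borel Anosov subgroups, and to \cite{LWW} in general. Benoist and Liang \cite{BL} extended the case $\mu=\rho$ of \eqref{eq:LWW} to closed subgroups and identified the optimal integrability exponent. The bottom of the Laplace spectrum was expressed through $\psi_\Gamma$ by Wolf and Zhang \cite{WZ}.

The work closest to Theorem~\ref{thm:main} is that of Wolf \cite{Wol}. He studies the functional $\mu_\Gamma$, which was defined spectrally in \cite[Prop.~5.1]{LWW}, and proves (i) and (iii) when $\psi_\Gamma$ is concave, for instance when $\Gamma$ is Zariski dense. In that case \eqref{eq:main} can also be derived from his results. He further shows that $L^2(\Gamma\bk G)$ is tempered if the limit cone avoids all the cones spanned by $v_\alpha$ and $\iota v_\alpha$. Concavity fails in general (see Subsection~\ref{ss:sl4}), and our proof replaces it by the exact identity (ii). Upper bounds for matrix coefficients by spherical functions go back to Cowling \cite{Cow}, whose result is used in \cite{LWW}. We use positive eigenfunctions instead, following Furstenberg, Karpelevich and Sullivan \cite{Fur,Kar,Sul}; these also play a central role in \cite{EO}.

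The first Zariski dense non-tempered subgroups of infinite covolume in simple groups of higher rank were found by Fraczyk and Oh \cite{FO} in $\mathrm{SO}(n,2)$. They are not Borel Anosov. Non-temperedness in Theorem~\ref{thm:anosov}(ii) can also be read off from the criterion of Benoist and Kobayashi \cite{BK}.

The groups in Theorem~\ref{thm:anosov}(i) are deformations of the reducible representations studied by Barbot \cite{Bar}. Bronstein and Davalo \cite{BD} constructed Anosov deformations of these from holomorphic $\frac32$-differentials. We use the same data, and our flat connection differs from theirs by a sign. Yao and Zhang \cite{YZ} proved that the critical exponent of $\rho$ initially \emph{decreases} along the Bronstein--Davalo family. They also found small deformations whose limit curve has Hausdorff dimension greater than $\frac32$. That dimension is governed by a functional which is not $\iota$-invariant, so this inequality does not by itself imply non-temperedness. Our construction resembles Uhlenbeck's construction of almost-Fuchsian groups \cite{Uhl}. The associated Higgs fields are nilpotent, and our upper bound on Cartan projections is of the same kind as the domination results of Li \cite{Li} and Dai--Li \cite{DL}.

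\subsection{Outline of the paper}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. In Section~\ref{sec:positive} we show that positive ground states of the Laplacian are joint eigenfunctions, and that their parameter controls the whole joint spectrum. In Section~\ref{sec:growth} we compute this parameter from $\psi_\Gamma$ and prove Theorem~\ref{thm:main}. Section~\ref{sec:sl3} contains the construction in $\SL_3(\R)$. Section~\ref{sec:examples} treats the remaining examples and proves Corollary~\ref{cor:optimal}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Fix an Iwasawa decomposition $G=KAN$ with $\fa=\operatorname{Lie}A$ and open Weyl chamber $\fa_+$. Norms and inner products come from the Killing form. The Cartan projection $\mu_+(g)\in\ap$ is defined by $g\in K\exp(\mu_+(g))K$. We have $\iota=-w_0$ for the longest element $w_0\in W$, and $\iota v_\alpha=v_{\iota\alpha}$.

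Every $\lambda\in\fa^\ast$ equals $\sum_{\alpha\in\Pi}\lambda(v_\alpha)\alpha$, and $\lambda\le\mu$ holds if and only if $\lambda(v_\alpha)\le\mu(v_\alpha)$ for all $\alpha\in\Pi$. Let $\lambda^+$ be the element of $W\lambda$ in $\aps$. Then $\lambda\le\lambda^+$, and for $\mu\in\aps$
\begin{equation}\label{eq:conv}
\conv(W\mu)=\{\lambda\in\fa^\ast\mid\lambda^+\le\mu\}
\end{equation}
by \cite[Lemma~IV.8.3]{Hel}.

\subsection{The growth indicator function}
Following Quint \cite{Qui}, put $\psi_\Gamma(0)=0$ and, for $v\ne0$,
\[
\psi_\Gamma(v)=\|v\|\inf_{\mathcal C\ni v}\inf\Bigl\{s\in\R\Bigm|\sum_{\gamma\in\Gamma,\ \mu_+(\gamma)\in\mathcal C}e^{-s\|\mu_+(\gamma)\|}<\infty\Bigr\},
\]
where $\mathcal C$ runs over open cones. This function is positively homogeneous and upper semicontinuous. It equals $-\infty$ outside the \emph{limit cone} $\mathcal L_\Gamma$, the asymptotic cone of $\mu_+(\Gamma)$. If a linear form $\lambda$ exceeds $\psi_\Gamma$ on $\ap\setminus\{0\}$, then $\sum_\gamma e^{-\lambda(\mu_+(\gamma))}$ converges \cite[Lemme~III.1.3]{Qui}. Hence
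\begin{equation}\label{eq:divergence}
\sum_{\gamma\in\Gamma}e^{-s\rho(\mu_+(\gamma))}=\infty\quad\Longrightarrow\quad\delta'_\Gamma(\rho)\ge s-1.
\end{equation}

As in \cite{KMO}, a finitely generated $\Gamma$ is \emph{Borel Anosov} if there are $c,C>0$ with $\alpha(\mu_+(\gamma))\ge c|\gamma|-C$ for all $\alpha\in\Pi$ and $\gamma\in\Gamma$, where $|\gamma|$ is the word length. In that case $\mathcal L_\Gamma\subseteq\fa_+\cup\{0\}$.

\subsection{Spherical functions}
The functions $\phi_\lambda$, $\lambda\in\fa_\C^\ast$, are exactly the non-zero continuous solutions of
\begin{equation}\label{eq:product}
\int_K\phi(xky)\,dk=\phi(x)\phi(y),\qquad x,y\in G.
\end{equation}
They satisfy $\phi_{w\lambda}=\phi_\lambda$ for $w\in W$, $\phi_\lambda(g^{-1})=\phi_{-\lambda}(g)$, and $\Delta\phi_\lambda=(\|\rho\|^2-\langle\lambda,\lambda\rangle)\phi_\lambda$, where $\Delta\geq0$ is the Laplacian \cite[Ch.~IV]{Hel}. We use two further classical facts. First, $\phi_\lambda$ is positive if and only if $\lambda$ is real \cite{Fur,Kar}. Second, for $\nu\in\fa^\ast$ there are $c,C,d>0$ such that
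\begin{equation}\label{eq:asymptotics}
c\,e^{(\nu^+-\rho)(H)}\le\phi_\nu(\exp H)\le C(1+\|H\|)^d e^{(\nu^+-\rho)(H)},\qquad H\in\ap;
\end{equation}
see \cite{NPP} or \cite[Thm.~2.5]{Cow}.

\subsection{The joint spectrum}
For $g\in G$ and a right $K$-invariant function $f$ on $\Gamma\bk G$ define
\[
T_gf(x)=\int_Kf(xkg)\,dk.
\]
On $L^2(\Gamma\bk G)^K$ we have $\langle T_gf_1,f_2\rangle=\langle R(g)f_1,f_2\rangle$ and $T_g^\ast=T_{g^{-1}}$.

The joint spectrum $\spec$ is the set of parameters of the spherical representations in the support of $L^2(\Gamma\bk G)$ \cite[Prop.~2.2]{LWW}. It is closed and $W$-invariant, and its real part is bounded. In the direct integral decomposition of $L^2(\Gamma\bk G)^K$, the operator $T_g$ acts by $\phi_\lambda(g)$ and $\Delta$ acts by $\|\rho\|^2-\|\Re\lambda\|^2+\|\Im\lambda\|^2$. Therefore
\begin{equation}\label{eq:spectral}
\begin{gathered}
\|T_g\|=\sup_{\lambda\in\spec}|\phi_\lambda(g)|,\\
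E:=\min\sigma(\Delta)=\min_{\lambda\in\spec}\bigl(\|\rho\|^2-\|\Re\lambda\|^2+\|\Im\lambda\|^2\bigr).
\end{gathered}
\end{equation}
The last minimum is attained because $\spec$ is closed and $\Re\spec$ is bounded. We take the following results from \cite{LWW}.

\begin{proposition}[{\cite[Lemma~3.2, Prop.~3.3, Prop.~4.2, Thm.~4.4]{LWW}}]\label{prop:LWW}\
\begin{enumerate}
\item Let $\nu\in\aps$. If $\|T_{\exp H}\|\le C_\varepsilon e^{(\nu-\rho)(H)+\varepsilon\|H\|}$ for all $\varepsilon>0$ and $H\in\ap$, then $\Re\spec\subseteq\conv(W\nu)$.
\item $L^2(\Gamma\bk G)$ is tempered if and only if $\spec\subseteq i\fa^\ast$.
\item $\psi_\Gamma(v)\le\rho(v)+\sup_{\lambda\in\spec}\Re\lambda(v)$ for $v\in\ap$.
\item Let $\vartheta\colon\ap\to\R$ be continuous and positively homogeneous with $\psi_\Gamma\le\vartheta$. For $f\in C_c(\Gamma\bk G)$ and $\varepsilon>0$ there is $C>0$ with
\[
|\langle R(\exp H)f,f\rangle|\le Ce^{\vartheta(H)-2\rho(H)+\varepsilon\|H\|},\qquad H\in\ap.
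\]
\end{enumerate}
\end{proposition}

\section{Positive eigenfunctions and the joint spectrum}\label{sec:positive}

The aim of this section is to find a single real point of $\spec$ which dominates all others. Let $\mathcal P$ be the cone of smooth $\Gamma$-invariant functions $h\ge0$ on $G/K$ with $\Delta h=Eh$, and let $\mathcal P_1=\{h\in\mathcal P\mid h(e)=1\}$. By Harnack's inequality and elliptic estimates, $\mathcal P_1$ consists of positive functions and is a compact convex subset of $C^\infty(G/K)$.

\begin{lemma}\label{la:extreme}
The set $\mathcal P_1$ is not empty. If $h$ is an extreme point of $\mathcal P_1$, then there is $\nu\in\aps$ with $\|\nu\|^2=\|\rho\|^2-E$ and $T_gh=\phi_\nu(g)h$ for all $g\in G$.
\end{lemma}

\begin{proof}
The first statement is Sullivan's \cite{Sul}. If $\Gamma\bk G/K$ is compact, then $E=0$ and $1\in\mathcal P_1$. Otherwise exhaust it by relatively compact connected open sets. Their first Dirichlet eigenvalues decrease to $E$. The corresponding positive eigenfunctions, lifted to $G/K$ and normalized at $e$, subconverge to an element of $\mathcal P_1$ by Harnack's inequality. Torsion in $\Gamma$ plays no role, since the local estimates are applied on $G/K$.

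Let $h$ be extreme. The Casimir operator commutes with right translations, so $T_gh\in\mathcal P$. Since $G/K$ is homogeneous, Harnack's inequality gives $h(xkg)\le C_gh(x)$ with $C_g$ independent of $x\in G$ and $k\in K$. Hence $C_gh-T_gh\in\mathcal P$, and extremality forces $T_gh=\phi(g)h$ for some number $\phi(g)$.

Evaluating at $e$ gives $\phi(g)=\int_Kh(kg)\,dk$. Thus $\phi$ is smooth and positive, $\Delta\phi=E\phi$, and
\[
\int_K\phi(xkg)\,dk=\int_K(T_gh)(k'x)\,dk'=\phi(x)\phi(g).
\]
So $\phi$ is a positive spherical function. Therefore $\phi=\phi_\nu$ with $\nu\in\aps$, and $E=\|\rho\|^2-\|\nu\|^2$.
\end{proof}

\begin{proposition}\label{prop:leading}
There is a unique $\nu_\Gamma\in\aps$ with $\nu_\Gamma\in\spec$ and $\Re\spec\subseteq\conv(W\nu_\Gamma)$. It is Hermitian, and
\begin{equation}\label{eq:norm}
\|T_g\|=\phi_{\nu_\Gamma}(g)\qquad\text{for all }g\in G.
\end{equation}
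Moreover, every $h\in\mathcal P$ satisfies $T_gh=\phi_{\nu_\Gamma}(g)h$ for all $g\in G$.
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{eq:conv}. By the Krein--Milman theorem $\mathcal P_1$ has an extreme point $h$; let $\nu$ be as in Lemma~\ref{la:extreme}. We apply the Schur test with weight $h$. For $f\in L^2(\Gamma\bk G)^K$, the Cauchy--Schwarz inequality gives
\[
|T_gf|^2\le (T_gh)\,T_g(|f|^2/h)=\phi_\nu(g)\,h\,T_g(|f|^2/h).
\]
Integrating over $\Gamma\bk G$, we obtain
\[
\|T_gf\|_2^2\le\phi_\nu(g)\int_{\Gamma\bk G}\frac{|f|^2}{h}\,T_{g^{-1}}h=\phi_\nu(g)\phi_\nu(g^{-1})\|f\|_2^2.
\]
Since $\phi_\nu(g^{-1})=\phi_{\iota\nu}(g)$, this means
\begin{equation}\label{eq:schur}
\|T_g\|\le\bigl(\phi_\nu(g)\,\phi_{\iota\nu}(g)\bigr)^{1/2}.
\end{equation}
Put $\bar\nu=\frac12(\nu+\iota\nu)$. By \eqref{eq:asymptotics}, \eqref{eq:schur} and Proposition~\ref{prop:LWW}(i), we have $\Re\spec\subseteq\conv(W\bar\nu)$.

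Now let $\lambda\in\spec$ attain the minimum in \eqref{eq:spectral}. Then
\[
\|\nu\|^2=\|\rho\|^2-E=\|\Re\lambda\|^2-\|\Im\lambda\|^2\le\|\Re\lambda\|^2\le\|\bar\nu\|^2\le\|\nu\|^2.
\]
So equality holds throughout. By strict convexity of the norm, $\iota\nu=\nu$, $\Im\lambda=0$, and $\lambda$ is a vertex of $\conv(W\nu)$. Hence $\nu\in\spec$, and we may take $\nu_\Gamma=\nu$. Now \eqref{eq:spectral} gives $\|T_g\|\ge\phi_\nu(g)$, and \eqref{eq:schur} gives the reverse inequality.

By uniqueness, every extreme point of $\mathcal P_1$ has the same parameter $\nu_\Gamma$. The last statement therefore follows from the Krein--Milman theorem.
\end{proof}

\section{The joint spectrum and the growth indicator function}\label{sec:growth}

We now compute $\nu_\Gamma$ from $\psi_\Gamma$. Let
\[
I=\{\alpha\in\Pi\mid\langle\alpha,\nu_\Gamma\rangle>0\},
\]
which is $\iota$-invariant. Propositions~\ref{prop:LWW}(iii) and~\ref{prop:leading} give
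\begin{equation}\label{eq:upper}
\psi_\Gamma\le\rho+\nu_\Gamma.
\end{equation}
The main step is to locate directions in which this is an equality.

\begin{proposition}\label{prop:contact}
Let $v\in\ap$ satisfy $\iota v=v$ and $\alpha(v)=0$ for all $\alpha\in\Pi\setminus I$. Then $\psi_\Gamma(v)=(\rho+\nu_\Gamma)(v)$.
\end{proposition}

\begin{proof}
We may assume $\|v\|=1$. Suppose that $\psi_\Gamma(v)<(\rho+\nu_\Gamma)(v)$. We will show that $\|T_{\exp tv}\|$ is then smaller than \eqref{eq:norm} allows.

The stabilizer of $\nu_\Gamma$ in $W$ is generated by the reflections in the roots of $\Pi\setminus I$, so it fixes $v$. If $\nu$ is close enough to $\nu_\Gamma$, then $\nu^+=w\nu$ with $w$ in this stabilizer. Hence $\nu^+(v)=\nu(v)$ for $\nu$ in a neighborhood $U$ of $\nu_\Gamma$.

For each unit vector $H\in\ap$ there is $\nu\in U$ with
\[
\nu(v)<\nu_\Gamma(v)\qquad\text{and}\qquad\psi_\Gamma(H)<(\rho+\nu)(H).
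\]
Indeed, for $H=v$ take $\nu=\nu_\Gamma-\epsilon\langle v,\cdot\rangle$ with $\epsilon>0$ small. For $H\ne v$ take $\nu=\nu_\Gamma+\epsilon\langle H-v,\cdot\rangle$, and use \eqref{eq:upper} together with $\langle H-v,v\rangle<0<\langle H-v,H\rangle$.

By upper semicontinuity and compactness, there are $\nu_1,\dots,\nu_N\in U$ and $\varepsilon>0$ such that $\nu_j^+(v)<\nu_\Gamma(v)$ for all $j$ and
\[
\psi_\Gamma(H)\le\rho(H)+\max_j\nu_j(H)-\varepsilon\|H\|,\qquad H\in\ap.
\]
Let $f\in C_c(\Gamma\bk G)^K$. Proposition~\ref{prop:LWW}(iv), the inequality $\nu_j\le\nu_j^+$, and the lower bound in \eqref{eq:asymptotics} yield
\begin{equation}\label{eq:sum}
|\langle R(g)f,f\rangle|\le C_f\sum_{j=1}^N\phi_{\nu_j}(g),\qquad g\in G.
\end{equation}

Fix $t>0$ and put $a=\exp(tv)$. Since $\iota v=v$, we have $a^{-1}\in KaK$, so $T_a$ is self-adjoint. By \eqref{eq:sum} and \eqref{eq:product}, for all $n\ge1$,
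\[
|\langle T_a^nf,f\rangle|
\le\int_{K^{n-1}}|\langle R(ak_1a\cdots k_{n-1}a)f,f\rangle|\,dk_1\cdots dk_{n-1}
\le C_f\sum_{j=1}^N\phi_{\nu_j}(a)^n.
\]
So the spectral measure of $f$ for $T_a$ is supported in $[-B,B]$, where $B=\max_j\phi_{\nu_j}(a)$. The functions $f$ are dense in $L^2(\Gamma\bk G)^K$, hence $\|T_a\|\le B$. By \eqref{eq:norm},
\[
\phi_{\nu_\Gamma}(\exp tv)\le\max_j\phi_{\nu_j}(\exp tv)\qquad\text{for all }t>0.
\]
Letting $t\to\infty$ and using \eqref{eq:asymptotics}, we get $\nu_\Gamma(v)\le\max_j\nu_j^+(v)$. This is a contradiction.
\end{proof}

The next lemma shows that these directions suffice to determine $\nu_\Gamma$.

\begin{lemma}\label{la:order}
If $\mu\in\aps$ satisfies $\nu_\Gamma(v_\alpha)\le\mu(v_\alpha)$ for all $\alpha\in I$, then $\nu_\Gamma\le\mu$.
\end{lemma}

\begin{proof}
Write $\nu_\Gamma-\mu=\xi_+-\xi_-$, where $\xi_\pm$ are combinations with positive coefficients of two disjoint sets of simple roots. By assumption $\xi_+$ involves only roots outside $I$, so $\langle\xi_+,\nu_\Gamma\rangle=0$. Distinct simple roots have non-positive inner product, so $\langle\xi_+,\xi_-\rangle\le0$. Thus
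\[
\|\xi_+\|^2=\langle\xi_+,\nu_\Gamma\rangle-\langle\xi_+,\mu\rangle+\langle\xi_+,\xi_-\rangle\le0,
\]
and $\xi_+=0$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
Since $\nu_\Gamma$ is Hermitian and lies in $\aps$, \eqref{eq:upper} gives $b_\Gamma(\alpha)\le\nu_\Gamma(v_\alpha)$ for all $\alpha\in\Pi$. For $\alpha\in I$, Proposition~\ref{prop:contact} applies to $v_\alpha+\iota v_\alpha$ and gives equality. With Lemma~\ref{la:order} we obtain, for all $\mu\in\aps$,
\begin{equation}\label{eq:criterion}
\nu_\Gamma\le\mu\quad\Longleftrightarrow\quad b_\Gamma(\alpha)\le\mu(v_\alpha)\ \text{ for all }\alpha\in\Pi.
\end{equation}
Hence $\mu_\Gamma$ exists and equals $\nu_\Gamma$. Statements (i) and (ii) are contained in Proposition~\ref{prop:leading}, and (iii) is \eqref{eq:upper} together with Proposition~\ref{prop:contact}.

By (i) and \eqref{eq:conv}, the left side of \eqref{eq:main} is attained at $\mu_\Gamma$ and equals $\inf\{t\ge0\mid\mu_\Gamma\le t\mu\}$. By (ii) and \eqref{eq:asymptotics}, $\theta_\Gamma(\mu)$ equals the same infimum. Applying \eqref{eq:criterion} to $t\mu$ identifies it with the right side of \eqref{eq:main}. \qed

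\medskip
Corollary~\ref{cor:tempered} follows from Proposition~\ref{prop:LWW}(ii), because $\mu_\Gamma=0$ if and only if all $b_\Gamma(\alpha)$ vanish. Corollary~\ref{cor:comparison} follows from \eqref{eq:main} and the inequality $2b_\Gamma(\alpha)\le\max(0,\delta'_\Gamma(\mu))\,\mu(v_\alpha+\iota v_\alpha)$.

\section{Non-temperedness and the limit cone}\label{sec:sl3}

In this section $G=\SL_3(\R)$ and $K=\mathrm{SO}(3)$. For $H=\diag(t_1,t_2,t_3)$ the simple roots are $\alpha_1=t_1-t_2$ and $\alpha_2=t_2-t_3$, and $\rho=t_1-t_3$. In terms of the operator norm, $\rho(\mu_+(g))=\log\|g\|+\log\|g^{-1}\|$.

Let $S$ be a closed oriented surface with a metric $\g_0$ of curvature $-1$, and fix a square root $\mathcal K^{1/2}$ of its canonical bundle. By Riemann--Roch, the holomorphic sections of $\mathcal K^{3/2}$ form a space of dimension $|\chi(S)|>0$. For a section $q=q(z)\,dz^{3/2}$ and a conformal metric $\g=e^{2w}|dz|^2$, put $|q|_\g=|q(z)|e^{-3w/2}$.

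\begin{theorem}\label{thm:surface}
Let $q$ be a holomorphic section of $\mathcal K^{3/2}$ with $0<\max|q|_{\g_0}\le\frac15$. There is a faithful representation $j\colon\pi_1(S)\to\SL_3(\R)$ whose image $\Gamma$ is Zariski dense and Borel Anosov, and satisfies
\[
\delta'_\Gamma(\rho)\ge\frac1{\Area(\g_0)}\int_S|q|_{\g_0}^2\,dA_{\g_0}>0.
\]
As $\max|q|_{\g_0}\to0$, the cone $\mathcal L_\Gamma$ shrinks to the ray through $\diag(1,0,-1)$.
\end{theorem}

The idea is as follows. For a Fuchsian group in the block subgroup $\SL_2(\R)$, the number $\rho(\mu_+(\gamma))$ is the hyperbolic displacement of $\gamma$, so $\delta'_\Gamma(\rho)=0$. We add skew-symmetric terms to the corresponding flat connection. They cannot increase the growth of vectors, but flatness forces the metric on $S$ to shrink. The displacements therefore decrease, and the critical exponent increases.

\begin{lemma}\label{la:metric}
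There is a smooth function $u<0$ on $S$ such that $\g=e^{2u}\g_0$ has curvature
\begin{equation}\label{eq:gauss}
\kappa=-1-2|q|_\g^2
\end{equation}
and $m:=\max|q|_\g<\frac14$. Moreover, $m\to0$ as $\max|q|_{\g_0}\to0$.
\end{lemma}

\begin{proof}
Let $\Delta_0\ge0$ be the Laplacian of $\g_0$. Since $\kappa=e^{-2u}(\Delta_0u-1)$ and $|q|_\g^2=e^{-3u}|q|_{\g_0}^2$, equation \eqref{eq:gauss} reads
\begin{equation}\label{eq:pde}
\Delta_0u=1-e^{2u}-2e^{-u}|q|_{\g_0}^2.
\end{equation}
Put $M=\max|q|_{\g_0}$. As $2M^2\le\frac2{25}<\frac19\sqrt{8/9}$, there is $x\in(\sqrt{8/9},1)$ with $x(1-x^2)=2M^2$. The constant $0$ is a supersolution of \eqref{eq:pde} and the constant $\log x$ is a subsolution. So there is a smooth solution with $\log x\le u\le0$. It satisfies
\[
m^2\le x^{-3}M^2=\frac{1-x^2}{2x^2}<\frac1{16},
\]
and $x\to1$ as $M\to0$.

Finally, $(\Delta_0+V)u\le0$ for the positive function $V=(e^{2u}-1)/u$. If $u$ vanished somewhere, the strong maximum principle would give $u\equiv0$, and then $q=0$.
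\end{proof}

Let $P\to S$ be the circle bundle of $\g$-unit vectors in $\mathcal K^{-1/2}$. It is a double cover of the unit tangent bundle. If $\g=e^{2w}|dz|^2$ locally, then $P$ has coordinates $(z,\varphi)$ with $\varphi\in\R/4\pi\Z$, lying over the tangent vector $e^{-w+i\varphi}$. The expressions
\[
\eta=\eta_1+i\eta_2=e^{w-i\varphi}dz,\qquad
\omega=d\varphi+\ast dw,\qquad
Q=q(z)e^{-3w/2+3i\varphi/2}
\]
are globally defined on $P$. They are the canonical coframe, the Levi-Civita connection form, and the function given by $q$, and $|Q|=|q|_\g$. Define real $1$-forms $s_1,s_2$ by
\[
\zeta=s_1-is_2=Q\eta=q(z)e^{-w/2+i\varphi/2}dz.
\]
Using $dw\wedge dz=-i\,{\ast dw}\wedge dz$ and the holomorphy of $q$, we find
\begin{equation}\label{eq:structure}
d\eta=-i\omega\wedge\eta,\quad
d\omega=-\kappa\,\eta_1\wedge\eta_2,\quad
d\zeta=\tfrac i2\omega\wedge\zeta,\quad
\eta\wedge\zeta=0.
\end{equation}
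Also $\zeta\wedge\bar\zeta=|Q|^2\eta\wedge\bar\eta$, which means $s_1\wedge s_2=-|Q|^2\eta_1\wedge\eta_2$. Now put
\[
\Phi=\frac12\begin{pmatrix}\eta_1&\eta_2\\ \eta_2&-\eta_1\end{pmatrix},\quad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad
\Psi=\tfrac12\omega J,\quad
s=\begin{pmatrix}s_1\\s_2\end{pmatrix},
\]
and define an $\mathfrak{sl}_3(\R)$-valued $1$-form on $P$ by
\[
\Omega=\begin{pmatrix}\Phi+\Psi&s\\-s^T&0\end{pmatrix}.
\]

\begin{lemma}\label{la:flat}
$d\Omega+\Omega\wedge\Omega=0$.
\end{lemma}

\begin{proof}
In real form, the four equations \eqref{eq:structure} say that
\begin{gather*}
d\Phi+\Psi\wedge\Phi+\Phi\wedge\Psi=0,\qquad d\Psi=-\tfrac\kappa2\,\eta_1\wedge\eta_2\,J,\\
ds+\Psi\wedge s=0,\qquad\Phi\wedge s=0.
\end{gather*}
The upper right block of $d\Omega+\Omega\wedge\Omega$ is $ds+(\Psi+\Phi)\wedge s=0$. The lower left block is the negative transpose of $ds+(\Psi-\Phi)\wedge s=0$. The lower right entry is $-s^T\wedge s=0$. For the upper left block, note that $\Psi\wedge\Psi=0$, $\Phi\wedge\Phi=-\frac12\eta_1\wedge\eta_2\,J$, and $s\wedge s^T=|Q|^2\eta_1\wedge\eta_2\,J$. Hence this block equals
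\[
d\Psi+\Phi\wedge\Phi-s\wedge s^T=-\tfrac12\bigl(\kappa+1+2|Q|^2\bigr)\eta_1\wedge\eta_2\,J,
\]
which vanishes by \eqref{eq:gauss}.
\end{proof}

Let $\widehat P$ be the pullback of $P$ to the universal cover $\widetilde S$. Its fundamental group is generated by a fiber. On a fiber $\Omega=\frac12\diag(J,0)\,d\varphi$, which has trivial holonomy because $\varphi$ has period $4\pi$. So there is a map $F\colon\widehat P\to G$ with $F^{-1}dF=\Omega$, and along each fiber $F$ changes by right multiplication by $K$. Since $\Omega$ is $\pi_1(S)$-invariant, there is a homomorphism $j\colon\pi_1(S)\to G$ with $F(\gamma p)=j(\gamma)F(p)$. Fix $o\in\widetilde S$ and normalize $F$ to take values in $K$ on the fiber over $o$. Write $d(\gamma)=d_\g(o,\gamma o)$ and $r=\sqrt{1-16m^2}\in(0,1)$.

\begin{lemma}\label{la:cartan}
If $\mu_+(j(\gamma))=\diag(t_1,t_2,t_3)$, then $t_1$ and $-t_3$ lie between $\frac{1+r}4d(\gamma)$ and $\frac12d(\gamma)$. In particular,
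\begin{equation}\label{eq:cartan}
\rho(\mu_+(j(\gamma)))\le d(\gamma),\qquad\alpha_i(\mu_+(j(\gamma)))\ge\tfrac r2\,d(\gamma)\quad(i=1,2).
\end{equation}
\end{lemma}

\begin{proof}
Lift the tangent vectors of the unit speed $\g$-geodesic from $o$ to $\gamma o$ to a path $p(t)$ in $\widehat P$. Along this path $\eta=dt$ and $\omega=0$. The matrix $B(t)=F(p(0))^{-1}F(p(t))$ satisfies $B(d(\gamma))\in Kj(\gamma)K$ and
\[
\dot B=B\begin{pmatrix}1/2&0&a\\0&-1/2&b\\-a&-b&0\end{pmatrix},\qquad a(t)^2+b(t)^2\le m^2.
\]
For a row vector $y(t)=y(0)B(t)$ we get $\frac d{dt}|y|^2=y_1^2-y_2^2\le|y|^2$. Thus $\|B(t)\|\le e^{t/2}$, and so $t_1\le\frac12d(\gamma)$.

For the lower bound let $N=y_1^2-y_2^2-y_3^2$ and $k=\frac{1+r}2$. Then $\dot N=y_1^2+y_2^2-4ay_1y_3$, and
\[
\dot N-kN=(1-k)y_1^2-4ay_1y_3+ky_3^2+(1+k)y_2^2\ge0
\]
because $k(1-k)=4m^2\ge4a^2$. Starting from $y(0)=(1,0,0)$ we obtain $|y(t)|^2\ge N(t)\ge e^{kt}$. Hence $t_1\ge\frac k2d(\gamma)$.

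Replacing $\gamma$ by $\gamma^{-1}$ gives the bounds for $-t_3$. Finally, \eqref{eq:cartan} follows from $\rho=t_1-t_3$, $\alpha_1=2t_1+t_3$ and $\alpha_2=-t_1-2t_3$.
\end{proof}

Zariski density will be a consequence of fast growth.

\begin{lemma}\label{la:zariski}
Let $\Lambda<\SL_3(\R)$ be a subgroup whose non-trivial elements have spectral radius at least $1+c$ for a fixed $c>0$. If $\sum_{\gamma\in\Lambda}e^{-s\rho(\mu_+(\gamma))}$ diverges for some $s>1$, then $\Lambda$ is Zariski dense.
\end{lemma}

\begin{proof}
The hypotheses imply that $\Lambda$ is discrete, and they are preserved by conjugation and by passing to subgroups of finite index. A proper subalgebra of $\mathfrak{sl}_3(\R)$ that acts irreducibly on $\R^3$ is conjugate to $\mathfrak{so}(3)$ or $\mathfrak{so}(2,1)$. So if $\Lambda$ is not Zariski dense, we may assume that it lies in $\mathrm{SO}(3)$, in $\mathrm{SO}(2,1)$, or in a group of block triangular matrices.

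In the last case, let $\pi$ be the projection to the block diagonal group $L\cong\mathrm{GL}_2(\R)$. It preserves eigenvalues, so $\pi|_\Lambda$ is injective with discrete image. It does not increase $\|g\|$ or $\|g^{-1}\|$, so the series still diverges for $\pi(\Lambda)$. Hence we may assume that $\Lambda$ is a discrete subgroup of $H=\mathrm{SO}(3)$, $\mathrm{SO}(2,1)$ or $L$.

The series is then bounded by a multiple of $\int_He^{-s\rho(\mu_+(h))}dh$. This is clearly finite for $\mathrm{SO}(3)$. For $\mathrm{SO}(2,1)$ it is a multiple of $\int_0^\infty e^{-2sx}\sinh x\,dx$. For $L$, in the Cartan coordinates $\diag(e^{y+x},e^{y-x},e^{-2y})$, it is at most a multiple of
\[
\int_\R\int_0^\infty e^{-s\max(2x,\,3|y|)}\sinh(2x)\,dx\,dy.
\]
Both are finite for $s>1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
The function $d(\gamma)$ is comparable to the word length, and $\pi_1(S)$ is torsion-free. So \eqref{eq:cartan} shows that $j$ is faithful and that $\Gamma$ is discrete and Borel Anosov. It also gives $|\alpha_1-\alpha_2|\le(1-r)\rho$ on $\mathcal L_\Gamma$, and $r\to1$ as $\max|q|_{\g_0}\to0$.

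Let $h$ be the abscissa of convergence of $\sum_\gamma e^{-sd(\gamma)}$. By \eqref{eq:cartan}, the series $\sum_{\gamma\in\Gamma}e^{-s\rho(\mu_+(\gamma))}$ diverges for $0<s<h$. Thus $\delta'_\Gamma(\rho)\ge h-1$ by \eqref{eq:divergence}. Since $d_\g\le e^{\max u}d_{\g_0}$, we already have $h\ge e^{-\max u}>1$.

For the stated bound we use that $\g$ has negative curvature. Then $h$ is the topological entropy of its geodesic flow \cite{Man}, and Katok's inequality \cite{Kat} gives
\[
h^2\Area(\g)\ge2\pi|\chi(S)|=\Area(\g_0).
\]
Let $D$ be the mean of $|q|_{\g_0}^2$ with respect to $\g_0$. Integrating \eqref{eq:pde} and using $u\le0$ gives $\Area(\g)\le(1-2D)\Area(\g_0)$. Hence $h\ge(1-2D)^{-1/2}\ge1+D$.

Finally, apply Lemma~\ref{la:cartan} to the powers of $\gamma\ne1$. It shows that the logarithm of the spectral radius of $j(\gamma)$ is at least a quarter of the systole of $\g$. So $\Gamma$ is Zariski dense by Lemma~\ref{la:zariski}.
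\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:anosov}(i)]
If $\delta'_\Gamma(\rho)>0$, then $\mu_\Gamma\ne0$ by Theorem~\ref{thm:main}(iii), and $L^2(\Gamma\bk G)$ is not tempered. So Theorem~\ref{thm:surface} provides the surface groups.

To obtain free groups, cut $(S,\g_0)$ along a non-separating simple closed geodesic and glue $n$ copies in a chain. The fundamental group $\Lambda_n<\pi_1(S)$ of the resulting surface is free and convex cocompact. Its convex core has area $n\Area(\g_0)$ and two boundary geodesics of fixed length. A cutoff function of the core shows that the bottom of the spectrum of $\Lambda_n\bk\mathbb H^2$ is $O(1/n)$. By the Elstrodt--Patterson theorem, the critical exponent of $\Lambda_n$ for $\g_0$ tends to $1$.

For large $n$ this exponent exceeds $e^{\max u}$. Then \eqref{eq:cartan} shows that $\sum_{\gamma\in\Lambda_n}e^{-s\rho(\mu_+(j(\gamma)))}$ diverges for some $s>1$. So $j(\Lambda_n)$ is non-tempered by \eqref{eq:divergence} and Zariski dense by Lemma~\ref{la:zariski}. It is Borel Anosov by \eqref{eq:cartan}, because $\Lambda_n$ is convex cocompact, and its limit cone lies in that of $j(\pi_1(S))$.
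\end{proof}

\section{Examples and sharpness of the bounds}\label{sec:examples}

In the first two subsections $G$ has root system $A_2$, and $m$ now denotes the common multiplicity of the roots. Put $v_0=v_{\alpha_1}+v_{\alpha_2}$, so that $\rho(v_0)=2m$. The Hermitian functionals are the non-negative multiples of $\rho$, and Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:A2}
\mu_\Gamma=t_\Gamma\,\rho,\qquad t_\Gamma=\max\Bigl(0,\frac{\psi_\Gamma(v_0)}{2m}-1\Bigr).
\end{equation}

\subsection{The quaternionic and octonionic cases}
We prove Theorem~\ref{thm:anosov}(ii). Let $H<G$ be $\mathrm{Sp}(2,1)<\SL_3(\mathbb H)$, where $m=4$, or $F_{4(-20)}<E_{6(-26)}$, where $m=8$. The group $H$ has rank one, with positive roots $\beta$ and $2\beta$ of multiplicities $m$ and $m-1$.

Choose compatible Cartan decompositions, so that a Cartan subspace of $H$ is spanned by some $v\in\ap$. Since $v$ and $-v$ are conjugate in $H$, we have $\iota v=v$, and we may take $v=v_0$. The positive eigenvalues of $\operatorname{ad}v_0$ on the Lie algebra of $G$ are $1$ and $2$, so $\beta(v_0)=1$.

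Let $\Gamma<H$ be a uniform lattice. Then $\mu_+(\gamma)=t(\gamma)v_0$, where $t(\gamma)$ is proportional to the displacement in the symmetric space of $H$. It is therefore comparable to the word length, and $\Gamma$ is Borel Anosov in $G$. The number of $\gamma$ with $t(\gamma)\le T$ is comparable to the volume of a ball, which grows like $e^{(m+2(m-1))T}$. Hence $\psi_\Gamma(v_0)=3m-2$, and \eqref{eq:A2} gives $t_\Gamma=\frac{m-2}{2m}$. This is $\frac14$ for $m=4$ and $\frac38$ for $m=8$. \qed

\medskip
For $\mathrm{SU}(2,1)<\SL_3(\C)$ we have $m=2$, and the same computation gives exactly the borderline value $\psi_\Gamma(v_0)=\rho(v_0)$.

\subsection{Non-Hermitian polyhedra}
We prove Corollary~\ref{cor:optimal}. Let $\mu\in\aps$ be non-Hermitian and let $\Gamma$ be Borel Anosov with $t_\Gamma>0$. Then $\psi_\Gamma(v_0)>\rho(v_0)$, so $\delta'_\Gamma(\mu)>0$. By Theorem~\ref{thm:main},
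\[
\theta_\Gamma(\mu)=t_\Gamma\max_{\ap\setminus\{0\}}\frac\rho\mu=t_\Gamma\,c(\mu)\frac{\rho(v_0)}{\mu(v_0)},
\qquad
\delta'_\Gamma(\mu)\le t_\Gamma\max_{\mathcal L_\Gamma\setminus\{0\}}\frac\rho\mu.
\]
As $\mu$ is not proportional to $\rho$, the quotient $\rho/\mu$ attains its maximum over the chamber only on a wall. Since $\mathcal L_\Gamma$ avoids the walls, $\delta'_\Gamma(\mu)<\theta_\Gamma(\mu)$.

By Theorem~\ref{thm:anosov} we can choose $\Gamma$ with $\mathcal L_\Gamma$ arbitrarily close to the ray through $v_0$. Then $\theta_\Gamma(\mu)/\delta'_\Gamma(\mu)$ is arbitrarily close to $c(\mu)$. \qed

\subsection{A non-concave growth indicator function}\label{ss:sl4}
Let $\Gamma$ be a uniform lattice of the block subgroup $\SL_3(\R)$ in $G=\SL_4(\R)$, and write $H=\diag(t_1,\dots,t_4)\in\ap$. The limit cone is $\{t_2t_3=0\}$, which is not convex. On it $\psi_\Gamma=2(t_1-t_4)$ is the volume growth of $\SL_3(\R)$, and so
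\[
(\psi_\Gamma-\rho)(H)=\min(t_1,-t_4).
\]
We have $v_{\alpha_1}+v_{\alpha_3}=\diag(1,0,0,-1)$ and $v_{\alpha_2}\notin\mathcal L_\Gamma$. Hence $b_\Gamma(\alpha_1)=b_\Gamma(\alpha_3)=\frac12$ and $b_\Gamma(\alpha_2)=0$. Theorem~\ref{thm:main} shows that $\mu_\Gamma=\frac12(t_1-t_4)$ belongs to the joint spectrum. For $\mu=t_1$ we find $\delta'_\Gamma(\mu)=1$ and $\theta_\Gamma(\mu)=2=c(\mu)$. So Corollary~\ref{cor:comparison} is an equality in this example.

\end{document}
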